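# The Brauer–Manin Obstruction on Homogeneous Spaces of Groups with Wound Unipotent Radical

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a homogeneous space, with smooth connected geometric stabilizer, of an arbitrary smooth connected affine group over a global function field. We prove that the Brauer–Manin obstruction is the only one to the Hasse principle and to weak approximation on $X$. The same holds for strong approximation, under the usual isotropy condition. No assumption is made on the unipotent radical.

We also show that, over every global function field, the algebraic Brauer group can fail to explain the absence of rational points on such a space.

## 1. Introduction

Over a number field, Sansuc [San81] and Borovoi [Bor96] proved that the Brauer–Manin obstruction controls the Hasse principle and weak approximation on homogeneous spaces of connected affine groups with connected stabilizers. Their results use only the groups
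$$\text{Б}_S(X)=\ker\Big(\mathrm{Br}(X)/\mathrm{Br}(k)\to\prod_{v\notin S}\mathrm{Br}(X_{k_v})/\mathrm{Br}(k_v)\Big)$$
for finite sets $S$ of places. These come from the algebraic Brauer group $\mathrm{Br}_1(X)=\ker(\mathrm{Br}(X)\to\mathrm{Br}(X_{k_s}))$. Strong approximation was treated by Borovoi and Demarche [BD13].

Over a global function field, Demarche and Harari [DH22] proved all three statements for reductive groups with reductive stabilizers. Rosengarten [Ros21a] proved approximation theorems for certain quotients by commutative or pseudo-reductive groups. Đonlagić settled the commutative case [Don24]. He then obtained the Hasse principle and weak approximation, with $\text{Б}_S$, for smooth connected stabilizers in groups with *split* unipotent radical [Don25, Thm. 5.3.1].

This leaves the groups with non-split unipotent radical. Consequences of Tate duality are known to break down for noncommutative wound groups [Ros21c], so the right group of Brauer classes must also be found. Put
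$$\mathrm{Br}_\omega(X)=\{\alpha\in\mathrm{Br}(X):\alpha\text{ vanishes on }X(k_v)\text{ for almost all }v\}.$$
These classes can be paired with $X(k_\Omega)=\prod_vX(k_v)$, and they include the representatives of every $\text{Б}_S(X)$ with $S$ finite. For any smooth connected affine $G$ and any homogeneous space $X$ of $G$ with smooth connected geometric stabilizer, we prove:

- The closure of $X(k)$ in $X(k_\Omega)$ is $X(k_\Omega)^{\mathrm{Br}_\omega}$ (Theorem 4.3.1(a)).
- The groups $\text{Б}_S(X)$ suffice if $X_{k_s}$ is unirational, or if $G$ has commutative Cartan subgroups modulo its split unipotent radical (Theorem 4.3.1(b)). The second case contains [Don25, Thm. 5.3.1].
- The Brauer–Manin obstruction is the only one to strong approximation off a nonempty finite set of places satisfying the usual isotropy condition (Theorem 4.3.1(c)).

The passage from $\text{Б}_S$ to $\mathrm{Br}_\omega$ cannot simply be dropped. Over every global function field, we construct a space $X$ of a wound unipotent group of nilpotency class $2$ with $X(\mathbf A)^{\mathrm{Br}_1}\neq\varnothing$ and $X(k)=\varnothing$ (Theorem 5.2.1). Thus the literal extension of the theorems of Borovoi and Đonlagić to all $G$ is false. We do not decide whether $\mathrm{Br}_1$ suffices for torsors, or whether the Brauer group of a regular compactification suffices in general.

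*Section 2* studies spaces of nilpotent groups. We show that such a space is, up to $\mathbf G_a$-torsors, a single commutative torsor over a base whose local points are integral at almost all places. *Section 3* deals with the perfect part of $G$. In *Section 4* we combine the two, construct the Brauer classes and prove the main theorem. *Section 5* contains the counterexample. The *Appendix* states the results (A1)–(A7) that we quote, among them the abelianization theorem of [Don25].

*Remark 1.1 (conventions).* Throughout, $k$ is a global function field of characteristic $p$, with set of places $\Omega$. For $\Sigma\subseteq\Omega$, the ring of adeles with components in $\Sigma$ is $\mathbf A_\Sigma$.

The words *group* and *subgroup* refer to smooth connected affine algebraic groups; otherwise we say *group scheme*. A *space* of $G$ is a right homogeneous space with smooth connected geometric stabilizer. For a normal subgroup $N$, the quotient $X/N$ is again a space, and $X\to X/N$ is smooth with geometrically integral fibers.

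We write $\mathscr R_u(G)$ for the unipotent radical over the base field, $\mathscr R_{us}(G)$ for its largest split subgroup, and $G^\infty$ for the last term of the derived series. Cohomology is fppf, $\mathrm{Res}$ denotes Weil restriction, and $\widehat A=\mathcal{H}om(A,\mathbf G_m)$. The group $\text{Ш}^i_S$ consists of the classes that vanish at all places outside $S$, and $\text{Ш}^i_\omega$ is the union of these groups over finite $S$.

## 2. Towers of Commutative Torsors

A space of a nilpotent group is an iterated torsor under commutative groups. In this section we use a rigidity property, special to imperfection degree $1$, to reorder these torsors.

### 2.1. Two Lemmas on Wound Groups

When both factors are unirational, the first lemma is a case of Rosengarten's rigidity theorem [Ros23b, Thm. 1.3]. We need one factor to be arbitrary, so we include a proof.

**Lemma 2.1.1.** *Let $F$ be separably closed with $[F:F^p]=p$. Let $A,T$ be smooth connected $F$-varieties with $A$ unirational, and let $Z$ be a commutative group containing no $\mathbf G_a$. Then every morphism $h:A\times T\to Z$ has the form $h(a,\tau)=h_1(a)+h_2(\tau)$.*

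*Proof.* We must show that $h(a,\tau)-h(a',\tau)-h(a,\tau')+h(a',\tau')$ vanishes. A dense set of pairs $(a,a')$ can be joined by images of open subsets of $\mathbf P^1$. So we may assume that $A\subseteq\mathbf P^1$ is open and that $h$ vanishes on $\{a'\}\times T$ and $A\times\{\tau'\}$. The goal is then $h=0$.

This assertion is stable under extensions in $Z$, and it holds for tori by Rosenlicht's lemma. Extensions of $\mathbf G_a$ by tori split, so $Z$ is wound modulo its maximal torus. By (A1), we may take $Z=\ker P\subseteq\mathbf G_a^n$, where the principal part $P_0=\sum c_ix_i^{q_i}$ has no nonzero root in $F^n$. Put $q=\max q_i$.

The maps $h(\cdot,\tau)$, for $\tau\in T(F)$, have poles of order at most some $N$, and they are determined by their polar parts. We show that only finitely many polar parts can occur at each closed point of $\mathbf P^1\setminus A$. Since $T(F)$ is dense in the irreducible variety $T$, this gives $h=0$.

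At a rational point there is no pole, because the leading terms would give a root of $P_0$. Any other point has a uniformizer $\varpi=s^{p^m}-t$, where $s$ is a coordinate, $m\geq1$ and $t\in F\setminus F^p$. Choose a coefficient field and embed the completed local ring in $\Lambda=\overline F[[\varpi]]$. Since $dt/d\varpi=-1$, the powers $1,t,\dots,t^{q-1}$ form a basis of $\Lambda$ over $\Lambda^q$. They also form a basis of $F$ over $F^q$. Hence every basis of $F/F^q$ is a basis of $\Lambda/\Lambda^q$.

The elements $c_it^{jq_i}$, with $0\leq j<q/q_i$, are independent over $F^q$ by the assumption on $P_0$. Given $\zeta\in\Lambda[1/\varpi]^n$, write $\zeta_i=\sum_jt^j\zeta_{ij}^{q/q_i}$. Then $P_0(\zeta)=\sum c_it^{jq_i}\zeta_{ij}^q$, so
$$P_0(\zeta)\in\Lambda\ \Longrightarrow\ \zeta\in\Lambda^n.\tag{2.1}$$

The condition $P(\zeta)\in\Lambda$ on $\zeta\in(\varpi^{-N}\Lambda/\Lambda)^n$ is a system of polynomial equations over $\overline F$ in the coefficients of $\zeta$. Give the coefficients of $\zeta_i$ weight $1/q_i$. The equations have weight at most $1$, and by (2.1) their parts of weight $1$ have only the trivial common zero. So the system has finitely many solutions. ∎

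The second lemma is an elementary instance of the duality for wound groups due to Kato, Bertapelle and Suzuki (see [OS23, §2]).

**Lemma 2.1.2.** *Let $U\neq0$ be a commutative wound unipotent group over a local field $K$ of characteristic $p$. Then $\mathrm H^1(K',U)\neq0$ for some finite separable $K'/K$.*

*Proof.* Commutative unipotent groups have trivial $\mathrm H^2$, so we may pass to a quotient $U=\ker P$ as in (A1). Suppose that $P:K'^n\to K'$ is surjective for all $K'$.

Choose $t\in K\setminus K^p$ and put $\mathsf C(\sum_{i<p}t^ib_i^p)=b_{p-1}$. The trace of the residue of $ab\,dt$ identifies $K'$ with its Pontryagin dual, and under this identification the adjoint of Frobenius is $\mathsf C$. Therefore the adjoint map
$$P^*(\xi)=\Big(\sum\nolimits_j\mathsf C^j(a_{ij}\xi)\Big)_i$$
is injective on every $K'$.

With $q=\max q_i$, use coordinates $\xi=\sum_{m<q}t^m\xi_m^q$ on the source, and $\eta_i=\sum_{l<q/q_i}t^l\eta_{il}^{q/q_i}$ on the target. The term $\mathsf C^j(a_{ij}\xi)$ contributes to $\eta_{il}$ a linear form in the $\xi_m^{q_i/p^j}$. So $P^*$ is induced by a $K$-homomorphism $\varphi$ of vector groups, and the differential of $\varphi$ induces $P_0^*$.

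Since $P_0$ is injective, this linear map has dense image and is thus surjective. Hence $\varphi$ is smooth. It is injective on $K_s$-points, so it is an isomorphism. Then $P^*$ is surjective over $K$, and $P$ is injective on $K^n$. This is absurd, because $U(K)$ is a manifold of positive dimension. ∎

### 2.2. Reordering a Tower

**Definition 2.2.1.** A *step* is a $G$-equivariant morphism of spaces of $G$ which is a torsor under a commutative $k$-group whose action commutes with $G$. A space is a *tower* if a sequence of steps leads from it to $\operatorname{Spec}k$.

A commutative group is *strongly wound* if it has no nonzero unirational subgroup. Such a group is unipotent, and it remains strongly wound over $k_s$ by (A2). A tower is *strongly wound* if its steps can be chosen to have strongly wound groups.

A subgroup of the group of a step splits that step into two. If $G$ acts through a nilpotent quotient, then every space is a tower. Indeed, for a nontrivial central subgroup $Z_0$ of that quotient, $X\to X/Z_0$ is a torsor under $Z_0$ modulo the kernel of its action, and we conclude by induction.

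**Lemma 2.2.2.** *Let $X\to X_1$ and $X_1\to X_2$ be steps with groups $Z$ and $R$. If $Z$ contains no $\mathbf G_a$ and $R$ is unirational, then $X\to X_2$ is a step whose group is an extension of $R$ by $Z$.*

*Proof.* Replace $G$ by $G\times Z$. Over $k_s$, let $H\subseteq H_1\subseteq H_2$ be the stabilizers of a point of $X$ and of its images. They are smooth and connected, $H_1=H\times Z$, and $H_1$ is normal in $H_2$ with quotient $R$.

Let $\chi:H_1\to Z$ be the projection. The morphism $(g,h)\mapsto\chi(ghg^{-1})$ on $H_2\times H$ factors through $R\times H$ and vanishes on both axes. It is zero by Lemma 2.1.1, so $H$ is normal in $H_2$.

The quotient $E=H_2/H$ is a central extension of $R$ by $Z$. Its commutator pairing $R\times R\to Z$ vanishes by the same lemma. Left translation makes $H\backslash G\to H_2\backslash G$ an $E$-torsor. Finally, $E$ represents the functor of $G$-automorphisms of $X$ over $X_2$, so $E$ and its action descend to $k$. ∎

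**Proposition 2.2.3.** *Every tower $X$ admits a sequence of steps $X\to\cdots\to W\to Y$ such that the steps from $X$ to $W$ have group $\mathbf G_a$, the group of $W\to Y$ contains no $\mathbf G_a$, and $Y$ is a strongly wound tower.*

*Proof.* We use induction on $\dim X$, the case of a point being trivial. Consider all steps $X\to X_1$ whose target is a tower. If the group of one of them contains $\mathbf G_a$, apply the induction hypothesis to the tower $X/\mathbf G_a$.

Otherwise, choose such a step whose group has the largest dimension, and apply the induction hypothesis to $X_1$. If $X_1$ is not strongly wound, we obtain a step $X_1\to X_2$ to a tower, with nonzero unirational group. Lemma 2.2.2 then contradicts maximality. So we can take $W=X$ and $Y=X_1$. ∎

### 2.3. Strongly Wound Towers

**Proposition 2.3.1.** *Let $Y$ be a strongly wound tower.*

(a) *Every morphism from a unirational $k_s$-variety to $Y_{k_s}$ is constant.*

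(b) *For any integral model, $Y(k_v)=Y(\mathcal O_v)$ for almost all $v$. Hence $Y(k_\Omega)=Y(\mathbf A)$ and $\mathrm{Br}_\omega(Y)=\mathrm{Br}(Y)$.*

(c) *$Y(\mathbf A)^{\mathrm{Br}}=Y(k)$.*

(d) *$\mathrm H^3(Y,\mathbf G_m)=0$.*

*Proof.* We prove (a) and (b) by induction along a step $Y\to Y_1$ with strongly wound group $Z$. In (a), the image lies in one fiber, and a translate of it generates a unirational subgroup of $Z_{k_s}$.

In (b), for almost all $v$, the fiber over each point of $Y_1(k_v)=Y_1(\mathcal O_v)$ has an $\mathcal O_v$-point, by the theorems of Lang and Hensel. Moreover $Z(k_v)=Z(\mathcal O_v)$ for almost all $v$, by (A2).

Statement (c) holds for every affine variety, as observed by Harari and Voloch [HV13]. Fix $t\in k\setminus k^p$. For $\phi\in k[Y]$ and $b\in k$, the invariant of the cyclic algebra $[tb\phi,t)$ at $y_v$ is given by the trace of the residue of $b\phi(y_v)\,dt$. So if $y\in Y(\mathbf A)^{\mathrm{Br}}$, the adele $\phi(y)$ is orthogonal to $k$, and therefore lies in $k$.

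For (d), the group $\mathrm H^3(Y,\mathbf G_m)$ is torsion because $Y$ is regular. Over the perfect closure of $k$, the variety $Y$ is an affine space. Thus $\mathrm H^3(Y,\mu_l)=\mathrm H^3(k,\mu_l)=0$ for primes $l\neq p$, and there is no $l$-torsion. On the small étale site of $Y$, the $p$-th power map of $\mathbf G_m$ is injective. So the $p$-torsion is a quotient of $\mathrm H^2_{\text{ét}}(Y,\mathbf G_m/\mathbf G_m^p)$. This vanishes, since a Noetherian affine $\mathbf F_p$-scheme has $p$-cohomological dimension at most $1$ [SGA4, X, 5.1]. ∎

## 3. Simply Connected Groups

The unipotent radical of a perfect group need not be split, as $\mathrm{Res}_{k^{1/p}/k}(\mathrm{SL}_p)/\mu_p$ shows. We prove that a central extension removes this difficulty, and then study spaces with perfect stabilizers.

### 3.1. Covers and Their Radicals

**Definition 3.1.1.** A group is *simply connected* if it is perfect and its geometric reductive quotient is simply connected.

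For $\Sigma\subsetneq\Omega$, a $k$-group $G$ is *isotropic outside $\Sigma$* if each nontrivial perfect normal subgroup of $G/\mathscr R_u(G)$ contains $\mathbf G_m$ over $k_v$ for some $v\notin\Sigma$. By Chebotarev's theorem, this is automatic when $\Sigma$ is finite.

The next construction is modelled on the tame central extensions of [CP15, §5.1].

**Lemma 3.1.2.** *Every $k$-group $G$ has a central extension $G_1\to G$, with smooth connected kernel, such that $D=G_1^\infty$ is simply connected and:*

(a) *if $G/\mathscr R_{us}(G)$ has commutative Cartan subgroups, then so does $G_1/\mathscr R_{us}(G_1)$;*

(b) *if $G$ is isotropic outside $\Sigma$, then so is $D$.*

*Proof.* Let $K/k$ be a finite purely inseparable extension over which the geometric reductive quotient $\overline G$ is defined. Choose a central extension $\widetilde G$ of $\overline G$ by a torus $T$, with simply connected derived group. Put
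$$G_1=G\times_{\mathrm{Res}_{K/k}\overline G}\mathrm{Res}_{K/k}\widetilde G.$$
This is a central extension of $G$ by $\mathrm{Res}_{K/k}T$.

The map $G_{1,K}\to\widetilde G$ is surjective with smooth connected unipotent kernel, because the same holds for $G_K\to\overline G$ and $(\mathrm{Res}_{K/k}T)_K\to T$. So, over $\overline k$, the reductive quotient of $D$ maps onto the derived group of $\widetilde G$ with unipotent kernel. This kernel is central, since $[D,\mathscr R_u(G_1)]\subseteq\mathscr R_u(D)$ over $\overline k$. It is therefore trivial, and $D$ is simply connected.

(a) The group $\mathscr R_{us}(G)$ maps trivially to $\mathrm{Res}_{K/k}\overline G$, so it lifts to a split normal subgroup $U$ of $G_1$. Then $G_1/U$ embeds in $G/\mathscr R_{us}(G)\times\mathrm{Res}_{K/k}\widetilde G$. A Cartan subgroup projects into a Cartan subgroup of the first factor, and into the Weil restriction of a torus in the second.

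(b) Let $N\subseteq G_1$ be the preimage of $\mathscr R_u(G)$. It is solvable and normal, so $[D,N]\subseteq\mathscr R_u(D)$. Hence $D/\mathscr R_u(D)$ maps onto the derived group of $G/\mathscr R_u(G)$ with central kernel. Normality is transitive in pseudo-reductive groups [CGP15, 1.2.7], and a central extension of $\mathbf G_m$ by an affine group scheme of finite type contains $\mathbf G_m$. The claim follows. ∎

**Proposition 3.1.3.** *Let $D$ be a simply connected group over $F=k$ or $F=k_v$. Then $\mathscr R_u(D)$ is split and $\mathrm H^1(F,D)=1$. If $F=k$ and $D$ is isotropic outside $\Sigma\subsetneq\Omega$, then $D(k)$ is dense in $D(\mathbf A_\Sigma)$.*

*Proof. Step 1: the pseudo-reductive quotient.* Write $Q=D/\mathscr R_u(D)$ as $(Q_1/\mu)\times Q_2$, as in (A3). The geometric reductive quotient of $Q_1$ is a semisimple central cover of that of $Q_1/\mu$, and the kernel is the image of $\mu$. The target is simply connected, so this image is trivial and $\mu$ is unipotent. But $\mu$ embeds in a product of Weil restrictions of tori. Hence $\mu=1$.

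*Step 2: the radical.* To show that it is split, we may assume $\mathscr R_{us}(D)=1$. Then $U=\mathscr R_u(D)$ is wound. By (A1), $D$ is generated by tori and these centralize $U$, so $U$ is central.

Let $T$ be a maximal torus and $C$ its centralizer. Let $K$ be any sufficiently large finite separable extension of a completion of $F$ (of $F$ itself if $F$ is local). Then $T_K$ is split. By Step 1 and (A3), $Q(K)$ is a product of groups of points of split simply connected semisimple groups, so it is a perfect abstract group.

A generic cocharacter of $T_K$ gives an open subset $\mathbb A^a\times C_K\times\mathbb A^b$ of $D_K$ [CGP15, 2.1.8, 2.1.10]. Since $D_K$ is unirational, so is $C_K$. The geometric Picard group of $D$ vanishes, so $\mathrm{Pic}(D_K)=0$ by (A4), and hence $\mathrm{Pic}(C_K)=0$.

The group $C/U$ is a Cartan subgroup of $Q$, so it is commutative. The commutator map $C\times C\to U$ vanishes by Lemma 2.1.1, so $C$ is commutative too. Now
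$$\mathrm H^1(K,\widehat C)\subseteq\mathrm{Ext}^1(C_K,\mathbf G_m)\subseteq\mathrm{Pic}(C_K)=0,$$
and local duality (A5) gives $\mathrm H^1(K,C)=0$.

It follows that the connecting map $(C/U)(K)\to\mathrm H^1(K,U)$ is surjective. It is also the restriction of the connecting homomorphism $Q(K)\to\mathrm H^1(K,U)$, which is zero because $Q(K)$ is perfect. So $\mathrm H^1(K,U)=0$ for all large $K$, and $U=1$ by Lemma 2.1.2.

*Step 3.* The remaining assertions hold for $Q=Q_1\times Q_2$ by (A3). They pass to $D$, which is an extension of $Q$ by a split unipotent group and is isomorphic to $Q\times\mathbb A^n$ as a variety. ∎

### 3.2. Spaces with Perfect Stabilizer

**Proposition 3.2.1.** *Let $D$ be a simply connected $k$-group which is isotropic outside $\Sigma\subsetneq\Omega$. Let $E$ be a space of $D$ with perfect geometric stabilizer. Then $E(k)$ is nonempty and dense in $E(\mathbf A_\Sigma)$.*

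*Proof.* By (A7), some $D$-torsor maps to $E$, and this torsor is trivial by Proposition 3.1.3. So $E=H\backslash D$ with $H$ perfect. Lemma 3.1.2 gives $H=\widetilde H/\mu$, where $\widetilde H$ is simply connected and $\mu$ lies in its center $Z$.

Consider the connecting maps $\delta:\mathrm H^1(\cdot,H)\to\mathrm H^2(\cdot,\mu)$. Over $k_v$, the map $\delta$ is injective, because all inner forms of $\widetilde H$ have trivial $\mathrm H^1$.

Over $k$, it is surjective. Indeed, let $\eta\in\mathrm H^2(k,\mu)$. By (A7), its image in $\mathrm H^2(k,Z)$ comes from $\mathrm H^1(k,\widetilde H/Z)$. This class has no obstruction in $\mathrm H^2(k,Z/\mu)$, so it lifts to some $\xi\in\mathrm H^1(k,H)$. The difference $\eta-\delta\xi$ comes from $\mathrm H^1(k,Z/\mu)$, and the action of this group corrects $\xi$.

Now let $(e_v)\in E(\mathbf A_\Sigma)$. Its classes $\xi_v\in\mathrm H^1(k_v,H)$ are almost all trivial. For $v_0\notin\Sigma$, the map $\mathrm H^2(k_{v_0},\mu)=\widehat\mu(k_{v_0})^*\to\widehat\mu(k)^*$ is surjective. So, by (A5), the family $(\delta\xi_v)_{v\in\Sigma}$ comes from $\mathrm H^2(k,\mu)$. By the above, $(\xi_v)$ comes from $\mathrm H^1(k,H)$. Since $\mathrm H^1(k,D)=1$, it comes from a point $e\in E(k)$.

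Thus $e_v=ed_v$, where $d_v\in D(\mathcal O_v)$ can be arranged for almost all $v$ by Lang's theorem. It remains to approximate $(d_v)$ by an element of $D(k)$. ∎

## 4. Rational Points

We first relate an arbitrary space to a commutative torsor over a strongly wound tower. We then extend Brauer classes from the fibers of this torsor, descend them to the original space, and prove the main theorem.

### 4.1. Reduction to a Tower

Borovoi [Bor96, §4] and Đonlagić [Don25, Prop. 5.3.3] use an auxiliary torsor to absorb the toric quotient of the stabilizer. We adapt this idea to absorb its whole solvable quotient. Let $B_n\subseteq\mathrm{GL}_n$ be the upper triangular group.

**Proposition 4.1.1.** *Let $X$ be a space of $G$, and suppose that $D=G^\infty$ is simply connected. There is a diagram*
$$X\xleftarrow{\ \pi\ }X'\xrightarrow{\ f\ }W\longrightarrow Y$$
*with the following properties.*

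(a) *The map $\pi$ is a Zariski locally trivial torsor under $M=\mathrm{Res}_{L/k}B_n$, for some $n$ and some finite $L/k$.*

(b) *$Y$ is a strongly wound tower, and $W\to Y$ is a torsor under a commutative group $R$.*

(c) *There is a homomorphism $\lambda$ from $M_0=\mathrm{Res}_{L/k}\mathbf G_m^n$ to $R$ with $f(x'm)=f(x')\lambda(\overline m)$, where $\overline m$ is the image of $m$ in $M_0$. In particular, $X'\to Y$ factors through $X$.*

(d) *Suppose that $D$ is isotropic outside $\Sigma\subsetneq\Omega$, and let $\mathcal U\subseteq X'(\mathbf A_\Sigma)$ be open. Then $f(\mathcal U)$ is open. If it meets $W(k)$, then $\mathcal U$ meets $X'(k)$.*

(e) *If $X_{k_s}$ is unirational, or if $G/\mathscr R_{us}(G)$ has commutative Cartan subgroups, one can take $Y=\operatorname{Spec}k$.*

*Proof.* By the Lie–Kolchin theorem, over some finite $L/k$ we have $X_L=H\backslash G_L$ and a homomorphism $\rho:H\to B_n$ with scheme-theoretic kernel $H^\infty$. Then $\mathcal P=H\backslash(G_L\times B_n)$ is a $G_L$-equivariant $B_n$-torsor over $X_L$.

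Let $X'$ be the pullback of $\mathrm{Res}_{L/k}\mathcal P\to\mathrm{Res}_{L/k}X_L$ to $X$. It is an $M$-torsor. It is Zariski locally trivial, because $B_n$-torsors over semilocal rings are trivial.

The variety $X'$ is a space of $G'=G\times M$. A geometric stabilizer is the graph of a homomorphism $H_{\overline k}\to M_{\overline k}$ lifting $\rho$. Its kernel lies in $\ker\rho$, and contains $H^\infty$ since $M$ is solvable. So the stabilizer meets $D$ exactly in $H^\infty$. Hence the fibers of $X'\to X'/D$ are spaces of $D$ with perfect stabilizer.

Let $N\subseteq G'$ be the preimage of $\mathscr R_{us}(G'/D)$. The fibers of $X'/D\to X'/N$ are homogeneous under a split unipotent group. They are iterated $\mathbf G_a$-torsors, hence affine spaces.

The solvable group $G'/N$ has wound unipotent radical and commutative pseudo-reductive quotient. A Cartan subgroup contains the former by (A1), and surjects onto the latter. So $G'/N$ is its own Cartan subgroup, and is nilpotent. Proposition 2.2.3, applied to $X'/N$, gives $W$, $Y$ and $R$, where $R$ contains no $\mathbf G_a$. This proves (a) and (b).

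(c) The group $M$ is rational, so it acts trivially on $Y$ by Proposition 2.3.1(a). Its action on $W$ commutes with $R$, and is therefore given by a morphism $M\times Y\to R$. By Lemma 2.1.1, this morphism depends only on the first variable. The resulting homomorphism kills the split group $\ker(M\to M_0)$.

(d) The map $f$ is a composite of smooth surjections with geometrically integral fibers. Each is open on $\mathbf A_\Sigma$-points, by the implicit function theorem, the Lang–Weil estimates and Hensel's lemma. Their fibers over rational points are affine spaces or spaces as in Proposition 3.2.1. So we can lift a rational point one map at a time, staying inside the image of $\mathcal U$.

(e) In the first case, apply Proposition 2.3.1(a) to the surjection $X\to Y$. In the second, $G'/N$ is the image of a Cartan subgroup of $G/\mathscr R_{us}(G)\times M_0$, so it is commutative. Then $X'/N$ is a torsor under a commutative group $R'$, and we take for $W$ its quotient by $\mathscr R_{us}(R')$. ∎

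### 4.2. Construction of Brauer Classes

We use a relative form of [Don24, Def. 2.5]. Let $\mathcal F$ be the fppf sheaf on $Y$ of pairs $(\phi,\chi)$, where $\phi$ is an invertible function on $W$ and $\chi$ is a character of $R$ with $\phi(wr)=\phi(w)\chi(r)$. There is an exact sequence
$$0\to\mathbf G_m\to\mathcal F\to\widehat R\to0.$$

By Proposition 2.3.1(d), the pullback to $Y$ of any $a\in\mathrm H^2(k,\widehat R)$ lifts to $\mathrm H^2(Y,\mathcal F)$. Choose a lift, pull it back to $W$, and evaluate $\phi$ at the tautological point. This gives a class $\beta_a\in\mathrm{Br}(W)$. By the definition of $\mathcal F$,
$$\beta_a(wr)=\beta_a(w)+r\smile a\tag{4.1}$$
for points $w$ and $r$ with values in any $k$-scheme. For $y\in Y(k)$, the restriction of $\beta_a$ to the fiber $W_y$ represents the class $\Phi(a)$ of (A6).

**Lemma 4.2.1.** *Let $a\in\mathrm H^2(k,\widehat R)$.*

(a) *If $\lambda^*a\in\text{Ш}^2_\omega(\widehat M_0)$, then $f^*\beta_a=\pi^*\alpha_a$ for some $\alpha_a\in\mathrm{Br}(X)$.*

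(b) *If $a\in\text{Ш}^2_\omega(\widehat R)$, then $\alpha_a\in\mathrm{Br}_\omega(X)$.*

(c) *If $Y=\operatorname{Spec}k$ and $a\in\text{Ш}^2_S(\widehat R)$ with $S$ finite, then $\alpha_a$ represents an element of $\text{Б}_S(X)$.*

*Proof.* (a) The class $\mathrm{id}\smile\lambda^*a\in\mathrm{Br}(M_0)$ vanishes at the identity and over almost all $k_v$. It is zero, because $\text{Б}_S(M_0)=0$ for finite $S$ [Don25, proof of Lem. 5.2.4]. By (4.1), $f^*\beta_a$ therefore takes the same value at $x'$ and at $x'm$, for points with values in any scheme.

So the pullbacks of $f^*\beta_a$ along local sections of $\pi$ agree on overlaps. On a regular integral scheme, Brauer classes are determined at the generic point. By Mayer–Vietoris, these pullbacks glue to a class $\alpha_a$. The equality $\pi^*\alpha_a=f^*\beta_a$ holds over an open set on which $\pi$ is trivial, and hence everywhere.

(b) For almost all $v$ we have $a_v=0$, so $\beta_a$ is constant on the fibers of $W(k_v)\to Y(k_v)$. For almost all $v$, Proposition 2.3.1(b) and Lang's theorem show that each such fiber contains an $\mathcal O_v$-point, at which $\beta_a$ vanishes. Thus $\beta_a\in\mathrm{Br}_\omega(W)$. We conclude by the surjectivity of $X'(k_v)\to X(k_v)$.

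(c) For $v\notin S$, the lift of $a$ comes over $k_v$ from $\mathrm{Br}(k_v)$. So $\pi^*\alpha_a$ is constant over $k_v$. The same is true of $\alpha_a$, since $\pi$ has a rational section. ∎

### 4.3. The Main Theorem

**Theorem 4.3.1.** *Let $G$ be a smooth connected affine algebraic group over a global function field $k$. Let $X$ be a homogeneous space of $G$ with smooth connected geometric stabilizer.*

(a) *The closure of $X(k)$ in $X(k_\Omega)$ equals $X(k_\Omega)^{\mathrm{Br}_\omega}$. In particular, $X(k)\neq\varnothing$ if the latter set is nonempty.*

(b) *Suppose that $X_{k_s}$ is unirational, or that $G/\mathscr R_{us}(G)$ has commutative Cartan subgroups. If $X(k_\Omega)\neq\varnothing$, then $\overline{X(k)}=X(k_S)^{\text{Б}_S}$ for every finite $S\subseteq\Omega$. For $S=\varnothing$, this says that $\text{Б}_\varnothing(X)$ gives the only obstruction to the Hasse principle.*

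(c) *Let $S_0\subseteq\Omega$ be finite and nonempty, and put $\Sigma=\Omega\setminus S_0$. If $G$ is isotropic outside $\Sigma$, then $X(k)$ is dense in the image of $X(\mathbf A)^{\mathrm{Br}}$ in $X(\mathbf A_\Sigma)$.*

*Proof.* In (a) and (b), the closure of $X(k)$ lies in the Brauer–Manin set, by reciprocity and continuity. Replace $G$ by the extension of Lemma 3.1.2, under which the stabilizers stay smooth and connected. Take the diagram of Proposition 4.1.1.

(a) Let $x\in X(k_\Omega)^{\mathrm{Br}_\omega}$. By Proposition 2.3.1(b) and (c), its image in $Y$ is a rational point $y$. Lift $x$ to $x'\in X'(k_\Omega)$ and put $w=f(x')\in W_y(k_\Omega)$. By Lemma 4.2.1, $w$ is orthogonal to $\beta_a$ for all $a\in\text{Ш}^2_\omega(\widehat R)$.

Let $S$ be finite, and let $\mathcal U\subseteq X(k_S)$ be an open neighborhood of $x_S$. By (A6), the open neighborhood $f(\pi^{-1}\mathcal U)$ of $w_S$ meets $W_y(k)$. By Proposition 4.1.1(d), $\pi^{-1}\mathcal U$ meets $X'(k)$. So $\mathcal U$ meets $X(k)$.

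(b) Here we can take $Y=\operatorname{Spec}k$. Extend a point of $X(k_S)^{\text{Б}_S}$ arbitrarily to $x\in X(k_\Omega)$. For this $S$, the preceding argument uses only the classes $\alpha_a$ with $a\in\text{Ш}^2_S(\widehat R)$. These lie in $\text{Б}_S(X)$ by Lemma 4.2.1(c).

(c) Let $x\in X(\mathbf A)^{\mathrm{Br}}$ and lift it to $x'\in X'(\mathbf A)$. As in (a), $w=f(x')$ lies in $W_y(\mathbf A)$ for some $y\in Y(k)$, and $W_y$ has a rational point $w_0$. Write $w=w_0r$ with $r\in R(\mathbf A)$.

Let $\mathcal U\subseteq X(\mathbf A_\Sigma)$ be an open neighborhood of $x_\Sigma$. The set $\mathcal V=f(\pi^{-1}\mathcal U)$ is open and stable under $\lambda(M_0(\mathbf A_\Sigma))$. Choose a compact open subgroup $\mathcal K\subseteq R(\mathbf A_\Sigma)$ with $w_\Sigma\mathcal K\subseteq\mathcal V$. The open subgroup
$$J=R(k)\cdot\lambda(M_0(\mathbf A))\cdot\big(R(k_{S_0})\times\mathcal K\big)$$
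has finite index in $R(\mathbf A)$, by the finiteness of class numbers [Con12, Thm. 1.3.1].

By (A5), any character of $R(\mathbf A)/J$ is given by a class $a\in\mathrm H^2(k,\widehat R)$. By local duality, $\lambda^*a$ vanishes at every place, so $\alpha_a$ is defined. Using (4.1), we find
$$0=\langle x,\alpha_a\rangle=\langle w,\beta_a\rangle=\langle w_0,\beta_a\rangle+\langle r,a\rangle=\langle r,a\rangle.$$
Hence $r\in J$. If $r_0\in R(k)$ is the first factor in a decomposition of $r$, then $w_0r_0\in W(k)\cap\mathcal V$. Proposition 4.1.1(d) finishes the proof. ∎

## 5. Insufficiency of the Algebraic Brauer Group

We construct a homogeneous torsor $X\to Y$ whose fibers over rational points all violate the Hasse principle. The geometric line bundles responsible for this do not extend to $X_{k_s}$, so $\mathrm{Br}_1(X)$ does not detect the violation.

### 5.1. A Homogeneous Torsor

Fix $t\in k\setminus k^p$. Let $\mathcal A$ be the ring scheme with $\mathcal A(\Lambda)=\Lambda[\theta]/(\theta^p-t)$. For $z=\sum_{i<p}z_i\theta^i$, the power $z^p=\sum t^iz_i^p$ is a scalar. Put $\kappa(z)=z_{p-1}$, and define smooth homomorphisms $\mathcal A\to\mathbf G_a$ by
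$$\wp(z)=z^p-\kappa(z),\qquad\ell(z)=z^{p^2}+\kappa(z).$$
Let $\nu=\ker\wp$ and $V=\ker\ell$.

The logarithmic derivative in $\theta$ gives an exact sequence [Oes84, VI.5]
$$1\to\mathbf G_m\to\mathrm{Res}_{k^{1/p}/k}\mathbf G_m\to\nu\to0.\tag{5.1}$$
Thus $\nu$ is wound, and it is the complement in $\mathbf P^{p-1}$ of the hypersurface $\sum t^iz_i^p=0$.

Over $k^{1/p}$, use the coordinates $u=\sum t^{i/p}y_i$ and $y_1,\dots,y_{p-1}$ on $\mathcal A$. The equation of $V$ becomes $y_{p-1}=-u^{p^2}$. So $V_{k^{1/p}}\simeq\mathbb A^{p-1}$, and $V$ is connected.

The group $V(K)$ is finite for every finite separable $K/k$. Indeed, let $y\in V(K)$ and $x=y^p\in K$. The Cartier operator sends $x\,dt$ to $-x^p\,dt$. Hence $pw(x)+w(dt)\geq\min(w(x)+w(dt),0)$ at every place $w$, which confines $x$ to a fixed Riemann–Roch space. In particular, $V$ is wound.

For $c\in K^\times$, consider the $\nu$-torsor over $(V\times V)_K$ given by
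$$X_c=\{(y,y',z)\in V\times V\times\mathcal A:\ \wp(z)=c\,y^py'^p\}.$$

**Lemma 5.1.1.** *The variety $X_c$ is a space of a wound unipotent $K$-group $G_c$ which is a central extension of a commutative group by $\nu$. The subgroup $\nu$ acts by translation on $z$.*

*Proof.* We use a variant of the pairing in Gabber's example [CGP15, B.2.9]. The bi-additive map $\langle\eta,y\rangle=\eta^py-y^p\eta$ on $\mathcal A$ satisfies
$$\wp\langle\eta,y\rangle=y^p\ell(\eta)-\eta^p\ell(y).\tag{5.2}$$

Let $B=\{(u,\eta)\in V\times\mathcal A:\ell(\eta)=cu^p\}$, an extension of $V$ by $V$. Let $G_c$ consist of the tuples $(u,\eta,u',\eta',\zeta)\in B\times B\times\mathcal A$ with $\wp(\zeta)=cu^pu'^p$. To multiply two tuples, add the components in $B\times B$ and take
$$\zeta=\zeta_1+\zeta_2+\langle\eta_2,u_1'\rangle+\langle\eta_2',u_1\rangle.$$
By (5.2), this defines a central extension of $B\times B$ by $\nu$. It acts on $X_c$ by
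$$(y,y',z)\mapsto\big(y+u,\ y'+u',\ z+\zeta+\langle\eta,y'\rangle+\langle\eta',y\rangle\big).$$
The action is transitive. The stabilizer of the origin is defined by $u=u'=\zeta=0$, so it is $V\times V$. ∎

**Lemma 5.1.2.** *For $c\in k_s^\times$, the torsor $X_c\to V\times V$ has no section over $k_s$.*

*Proof.* Let $y$ be the tautological point of $V$ and put $x=y^p\in k_s[V]$, so that $y_{p-1}=-x^p$. The ring $k_s[V]$ is generated by $x,y_0,\dots,y_{p-2}$, subject to one relation that is monic of degree $p$ in $y_0$. It therefore has the basis $y_0^e\mathfrak m$, where $0\leq e<p$ and $\mathfrak m$ is a monomial in $x,y_1,\dots,y_{p-2}$. Give $x$ weight $1$ and each $y_i$ weight $p$.

The ring $\mathcal A(k_s[V])$ is the polynomial ring $k_s^{1/p}[y,y_1,\dots,y_{p-2}]$, with basis $y^e\mathfrak m$. Let $\mathfrak m$ have weight $n$ and let $\gamma\in k_s^{1/p}$. Then:

- $(\gamma y^e\mathfrak m)^p=\gamma^px^e\mathfrak m^p$ has weight $e+pn$, and distinct monomials give distinct basis monomials;
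- $\kappa(\gamma y^e\mathfrak m)=\kappa(\gamma y^e)\mathfrak m$ is a combination of basis monomials of weight $pe+n$.

The same holds on $V\times V$, with one weight for each factor.

Suppose that $z^p-\kappa(z)=cxx'$. Let $d$ be the largest value of $e+pn$, for the first factor, among the monomials of $z$. Assume that $n\geq p$ for one of them, so that $d\geq p^2$. Then $pe+n<d$ for every monomial: if $n\geq p$ then $pe+n<e+pn$, and otherwise $pe+n<p^2$. So the terms of weight $d$ in $z^p$ are not cancelled, which is impossible.

Thus $n<p$ always, and $\mathfrak m=x^n$. The same is true for the second factor. Each of the weights $e+pn$ and $pe+n$ now determines $(e,n)$.

Let $\gamma_1$ and $\gamma_2$ be the coefficients of $yy'$ and $xx'$ in $z$. In weights $(p,p)$ and $(1,1)$, the equation reads
$$\gamma_2^px^px'^p=\sum_{i,j}\kappa(\gamma_1\theta^{i+j})\,y_iy_j',\qquad\gamma_1^p-\kappa(\gamma_2)=c.$$
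The coefficients of $y_0y_j'$ in the first identity give $\kappa(\gamma_1\theta^j)=0$ for $0\leq j<p$. So $\gamma_1=0$, and then $\gamma_2=0$. This contradicts $c\neq0$. ∎

### 5.2. The Counterexample

**Theorem 5.2.1.** *Over every global function field $k$, there exist a smooth connected wound unipotent group $G$ of nilpotency class $2$ and a homogeneous space $X$ of $G$, with smooth connected geometric stabilizer, such that*
$$X(\mathbf A)^{\mathrm{Br}_1}\neq\varnothing\qquad\text{and}\qquad X(k)=\varnothing.$$

*Proof. Step 1: a torsor that violates the Hasse principle.* Choose a place $v_0$ whose degree is divisible by $p$, and an Artin–Schreier extension of $k$ ramified exactly at $v_0$. Let $K$ be its compositum with the constant extension of degree $p$. Then $\Gamma=\mathrm{Gal}(K/k)\simeq(\mathbf Z/p)^2$, and all decomposition groups are cyclic.

Two generators of $\Gamma$ give an exact sequence
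$$0\to N\to\mathbf F_p[\Gamma]^2\to\mathbf F_p[\Gamma]\to\mathbf F_p\to0.$$
So $\mathrm H^1(\Gamma,N)=\widehat{\mathrm H}^{-1}(\Gamma,\mathbf F_p)=\mathbf F_p$. Restriction to a proper subgroup is multiplication by its index, hence zero. Therefore $\text{Ш}^1(N)\neq0$.

Put $Z=N^\vee\otimes\nu$. It is a quotient of $\mathbf F_p[\Gamma]^2\otimes\nu=(\mathrm{Res}_{K/k}\nu)^2$ by a smooth connected subgroup. For $F=k$ or $k_v$, sequence (5.1) gives $\nu(F_s)=F_s^\times/F_s^{\times p}=\mathrm H^1(F_s,\mu_p)$, and the other groups $\mathrm H^i(F_s,\mu_p)$ vanish. Hence $\mathrm H^1(F,Z)=\mathrm H^2(F,N^\vee\otimes\mu_p)$. By (A5), $\text{Ш}^1(Z)$ is dual to $\text{Ш}^1(N)$. Fix a nontrivial $Z$-torsor $E$ with points over every $k_v$.

*Step 2: the space $X$.* The subgroup $\wp(\mathcal A(K_w))\subseteq K_w$ is open, and it contains $\mathcal O_w$ for almost all $w$. Fix a place $w_0$ of $K$. Since $V(K)$ is finite, Riemann–Roch gives $c\in K^\times$ such that
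$$c\,y^py'^p\in\wp(\mathcal A(K_w))\qquad\text{for all }y,y'\in V(K)\text{ and }w\neq w_0.$$
By (5.1), $\mathrm H^1(K,\nu)$ embeds in $\mathrm{Br}(K)$. Reciprocity then shows that $X_c(K)\to V(K)^2$ is surjective.

Put
$$G=(\mathrm{Res}_{K/k}G_c)^2,\qquad X_1=(\mathrm{Res}_{K/k}X_c)^2,\qquad Y=\big(\mathrm{Res}_{K/k}(V\times V)\big)^2.$$
Let $X$ be the contracted product of $X_1$ and $E$ over the central subgroup $(\mathrm{Res}_{K/k}\nu)^2$ of $G$. It is a $Z$-torsor over $Y$. It is also a space of $G$: over $k_s$, its stabilizer is the product of a stabilizer of $X_1$ and the kernel of $(\mathrm{Res}_{K/k}\nu)^2\to Z$.

Since $X_1(k)\to Y(k)$ is surjective, the fiber of $X$ over each point of $Y(k)$ is isomorphic to $E$. So $X(k)=\varnothing$. On the other hand, the fiber over the origin has adelic points, and they are orthogonal to $\mathrm{Br}(Y)$.

*Step 3: $\mathrm{Br}_1(Y)\to\mathrm{Br}_1(X)$ is surjective.* Both varieties are geometrically affine spaces, and $\mathrm H^3(k,\mathbf G_m)=0$. By the Hochschild–Serre spectral sequence, it suffices to show that $\mathrm{Pic}(Y_{k_s})\to\mathrm{Pic}(X_{k_s})$ is bijective. The fibers of $X\to Y$ are geometrically affine spaces too. So this map is injective, with cokernel $\mathrm{Pic}(X_F)$, where $X_F$ is the generic fiber over $F=k_s(Y)$.

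Over $k_s$, the variety $X_1$ is a product of torsors $X_{c_j}$, where the $c_j$ are conjugates of $c$. An element $\chi=(\chi_j)$ of $N\subseteq\mathbf F_p[\Gamma]^2$ pushes $X_{k_s}$ out to the $\nu$-torsor
$$\wp(z)=\sum\nolimits_j\chi_jc_jx_jx_j'.$$
If $\chi\neq0$, restrict it to a factor with $\chi_j\neq0$. Lemma 5.1.2 shows that it is nontrivial.

Since $Y$ is an affine space over $k_s^{1/p}$, sequence (5.1) gives injections $\mathrm H^1(Y_{k_s},\nu)\hookrightarrow\mathrm{Br}(Y_{k_s})\hookrightarrow\mathrm{Br}(F)$. Choosing a basis of $N$, we can thus write $X_F=E_1\times\dots\times E_m$, where the $E_i$ are $\nu$-torsors with $\mathbf F_p$-independent classes in $\mathrm{Br}(F)$.

Each $E_i$ is the complement of a divisor $\Delta_i$ of degree $p$ in a Severi–Brauer variety $S_i$ with the corresponding Brauer class. Now
$$\mathrm{Pic}\Big(\prod S_i\Big)=\Big\{(n_i)\in\mathbf Z^m:\sum n_i[S_i]=0\Big\}=p\mathbf Z^m,$$
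and this group is generated by the $\Delta_i$. Hence $\mathrm{Pic}(X_F)=0$.

It follows that $X(\mathbf A)^{\mathrm{Br}_1}\neq\varnothing$. Finally, $G$ has class at most $2$ by construction, and it is not commutative by Theorem 4.3.1(b). ∎

*Remark 5.2.2.* By Theorem 4.3.1(a), this space has $X(k_\Omega)^{\mathrm{Br}_\omega}=\varnothing$. Its Brauer–Manin obstruction therefore needs classes that survive over $k_s$. Also, $G$ is its own Cartan subgroup and $\mathscr R_{us}(G)=1$. So "commutative" cannot be weakened to "of nilpotency class $2$" in Theorem 4.3.1(b).

## Appendix. Quoted Results

**(A1)** [CGP15, A.2.11 and App. B] Let $F$ be an infinite field of characteristic $p$. A perfect group is generated by tori, and hence unirational. The unipotent radical of $G/\mathscr R_{us}(G)$ is wound, both radicals commute with separable extensions, and tori act trivially on wound groups.

A commutative wound group has a filtration in which each quotient is the kernel of a smooth homomorphism
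$$P=\sum_i\sum_{p^j\leq q_i}a_{ij}x_i^{p^j}:\mathbf G_a^n\to\mathbf G_a$$
whose principal part $P_0=\sum c_ix_i^{q_i}$ has no nonzero root in $F^n$.

**(A2)** Unirationality of groups descends along separable extensions [Ros23b, Thm. 1.6]. A commutative $k$-group with no nonzero unirational subgroup has a Néron model of finite type over the curve of $k$ [OS23, Thm. 1.2(1)].

**(A3)** ([CGP15, Thm. 10.2.1], [Con12, §§2.3, 5.1]; see also [Don25, App. A].) Over a local or global function field, a perfect pseudo-reductive group has the form $(Q_1/\mu)\times Q_2$ with $\mu$ central. Here:

- $Q_1$ is a product of Weil restrictions of absolutely simple, simply connected semisimple groups and of basic exotic groups. It is perfect, and its center embeds in a product of Weil restrictions of tori.
- $Q_2$ is a product of Weil restrictions of basic non-reduced groups.

Each factor of $Q_1\times Q_2$ has trivial $\mathrm H^1$. It maps to a Weil restriction of an absolutely simple, simply connected semisimple group. This map is bijective on points over finite separable extensions and, in the global case, a homeomorphism on adelic points. So, by the theorem of Prasad and Margulis, each factor satisfies strong approximation off any place at which it is isotropic.

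**(A4)** (Gabber; [Ros21b, Prop. 3.2 and its proof].) For a perfect group $D$ over a field $F$, the map $\mathrm{Pic}(D)\to\mathrm{Pic}(D_{\overline F})$ is injective.

**(A5)** [Ros23a, §1.2] Let $A$ be a commutative affine group scheme of finite type, and write $(\cdot)^*=\mathrm{Hom}(\cdot,\mathbf Q/\mathbf Z)$. Over a local function field $K$, cup product puts $\mathrm H^i(K,A)$ and $\mathrm H^{2-i}(K,\widehat A)$ in Pontryagin duality, after profinite completion in degree $0$. Over $k$:

- every continuous character of finite order of $A(\mathbf A)/A(k)$ is given by cup product with a class in $\mathrm H^2(k,\widehat A)$;
- the sequence $\mathrm H^2(k,A)\to\bigoplus_v\mathrm H^2(k_v,A)\to\widehat A(k)^*\to0$ is exact;
- $\text{Ш}^2(A)$ is dual to $\text{Ш}^1(\widehat A)$.

**(A6)** [Don24, §2 and the proofs of Thms. 3.2 and 4.5] Let $E$ be a torsor over $k$ under a commutative group $R$. The construction of §4.2, with base $\operatorname{Spec}k$, defines a map $\Phi:\mathrm H^2(k,\widehat R)\to\mathrm{Br}(E)/\mathrm{Br}(k)$. Let $S$ be finite. If $e\in E(k_\Omega)$ is orthogonal to $\Phi(\text{Ш}^2_S(\widehat R))$, then $E(k)\neq\varnothing$ and $e_S$ lies in the closure of $E(k)$.

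**(A7)** [Don25, Thm. 4.3.4, with Cors. 2.1.14, 5.1.4 and 5.1.5] Over $k$, every class in the $\mathrm H^2$ set of a separable band represented by a perfect group is neutral. In particular, a space of $G$ with perfect geometric stabilizer receives an equivariant map from a $G$-torsor. Moreover, for a perfect $k$-group $H$ with center $Z$, the map $\mathrm H^1(k,H/Z)\to\mathrm H^2(k,Z)$ is surjective.
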